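# The tensor square conjecture for alternating groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $n\ge5$ the alternating group $A_n$ has an irreducible character whose square contains every irreducible character. This proves a conjecture of Heide, Saxl, Tiep and Zalesski and completes the solution of the tensor square problem for finite simple groups. The character is explicit and the proof uses no computer. We also prove that almost every irreducible character of $A_n$, in Plancherel measure, has this property, and that the cube of almost every irreducible character of $S_n$ contains every irreducible character of $S_n$.

## 1. Introduction

Call an irreducible character of a finite group *universal* if its square contains every irreducible character of the group.

### Previous results

Heide, Saxl, Tiep and Zalesski [HSTZ, Theorem 1.2 and Remark 1.3] proved that a simple group of Lie type has a universal character unless it is $\mathrm{PSU}_m(q)$ with $m\ge3$ coprime to $2(q+1)$, in which case it has none. They also treat the Tits group, and report O'Brien's verification for the sporadic groups and for $A_n$ with $5\le n\le17$. They conjectured that every simple alternating group has a universal character. Monteiro and Stasinski [MS], who proved an analogue for $\mathrm{GL}_n(q)$, point out that this is the only case left among simple groups.

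For symmetric groups, OpenAI recently proved Saxl's conjecture that staircase characters are universal [O1]. They also proved that $S_n$ has a universal character for $n\ne2,4,9$, using a computer for finitely many cases [O2]. These results do not settle the alternating case. A universal character of $S_n$ has the sign character in its square, so its partition is self-conjugate and its restriction to $A_n$ is reducible. Slonim's December 2026 account lists the alternating case as open [Sl, §9.2].

For typical characters, Sellke [Se] proved that a bounded power of a Plancherel-random irreducible character of $S_n$ contains every irreducible character, with high probability.

### New results

**Theorem A.** *For every $n\ge5$, the group $A_n$ has a universal character.*

The character is the restriction of $\chi^\mu$, where $\mu$ is a staircase with at most four rows lengthened (see §4). With [HSTZ] and the classification of finite simple groups, this gives the following.

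**Corollary.** *A nonabelian finite simple group has a universal character if and only if it is not isomorphic to $\mathrm{PSU}_m(q)$ with $m\ge3$ coprime to $2(q+1)$.*

Our second theorem shows that universality is typical. The Plancherel measure gives $\mu\vdash n$ probability $\chi^\mu(1)^2/n!$. Let $T(\nu)$ be the number of cells of $\nu\vdash n$ lying in columns of height greater than $\sqrt n\log n$.

**Theorem B.** *Let $\mu\vdash n$ be Plancherel-random. With probability tending to $1$:*

1. *the restriction of $\chi^\mu$ to $A_n$ is irreducible and universal;*
2. *$(\chi^\mu)^2$ contains $\chi^\nu$ for every $\nu\vdash n$ with $T(\nu)\le0.58\,n$;*
3. *$(\chi^\mu)^3$ contains every irreducible character of $S_n$, and $(\chi^\mu)^2$ does not.*

Thus the universal characters of $A_n$ satisfy $\sum\chi(1)^2=(1-o(1))|A_n|$. Theorem B follows from a deterministic criterion.

**Theorem C.** *Fix $\varepsilon>0$ and let $n$ be sufficiently large. Suppose that $\mu\vdash n$ has $k\ge(1+\varepsilon)\sqrt n$ distinct parts, and that*
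$$am^3\le n^{0.501}\quad\text{whenever $a$ is a part of $\mu$ or of $\mu'$ with multiplicity $m$.}\tag{H}$$
*Then $(\chi^\mu)^2$ contains $\chi^\nu$ whenever $T(\nu)\le(k^2-\varepsilon n)/2$. In particular, it contains $\chi^\nu$ or $\chi^{\nu'}$ for every $\nu\vdash n$.*

### Methods and credit

The tensors of §3 go back to Ikenmeyer [I]. Lemma 1 adapts the cutting argument of [O1], in the form given in [Sl]. The odd case of Lemma 2 and Proposition 3 are due to [O1], and we include proofs. Several paths are also combined in [O2], and the use of (F4) below to decompose shapes follows Luo and Sellke [LS].

The new ingredients for Theorem A are a two-row diagram of even size and the choice of shapes that are not self-conjugate. For Theorem C they are a second-moment bound valid for any block of rows, a random packing argument, and an exact decomposition of $\mu$ into three pieces.

## 2. Notation and standard facts

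We identify partitions with Young diagrams. We write $\nu'$ for the conjugate, $\Sigma_j(\nu)=\nu_1+\dots+\nu_j$, and $\trianglerighteq$ for dominance. The partition $\alpha\cup\beta$ has the rows of both $\alpha$ and $\beta$, and $\alpha+\beta$ has the columns of both. Put $\rho_k=(k,k-1,\dots,1)$ and $N_k=k(k+1)/2$.

The *support* of a complex $S_n$-module is the set of $\nu$ such that the Specht module $S^\nu$ occurs in it. Let $K(\mu)$ be the support of $S^\mu\otimes S^\mu$. Then $K(\mu)=K(\mu')$.

For sets of partitions, $\mathcal A*\mathcal B$ is the union of the supports of $\operatorname{Ind}(S^\alpha\boxtimes S^\beta)$ over $\alpha\in\mathcal A$ and $\beta\in\mathcal B$. This product is commutative and associative. Let $[\gamma]=\{\nu:\nu\trianglerighteq\gamma\}$, so that $[1^m]$ is the set of all partitions of $m$.

* **(F1)** By Young's rule, $[\gamma]$ is the support of the permutation module $M^\gamma$. Hence $[\gamma]*[\delta]=[\gamma\cup\delta]$.
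* **(F2)** If $\tau\subseteq\nu$, then $\nu\in\{\tau\}*\{\xi\}$ for some $\xi\subseteq\nu$, by the branching rule.
* **(F3)** Suppose $\nu'_j=x_j+y_j$ with nonnegative integers $x_j,y_j$. Let $\alpha$ and $\beta$ have column heights $(x_j)$ and $(y_j)$, sorted. Then $\nu\in\{\alpha\}*\{\beta\}$. For one column this is Pieri's rule, and triples with positive Littlewood–Richardson coefficient are closed under addition [Z].
* **(F4)** If $\xi\in K(\alpha)$ and $\zeta\in K(\beta)$, then $\xi+\zeta\in K(\alpha+\beta)$ by the semigroup property [CHM]. Applying this to $\alpha',\beta'$ gives also $\xi+\zeta\in K(\alpha\cup\beta)$.

## 3. Cyclic submodules of tensor squares

A *$\mu$-diagram* is a finite set $D$ of cells, each with a position $(i,j)\in\mathbb Z_{>0}^2$, such that row $i$ and column $i$ each contain $\mu'_i$ cells. Several cells may have the same position. The *level* of a cell is $i+j-1$.

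Let $V$ have orthonormal basis $e_1,e_2,\dots$. On each row of $D$, with $r$ cells say, place the tensor
$$\sum_{\pi\in S_r}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\dots\otimes e_{\pi(r)}.$$
Let $u_D\in V^{\otimes D}$ be the product of these tensors. Define $v_D$ in the same way from the columns. Both are defined up to sign, and both are polytabloids generating $S^\mu$. Put
$$w_D=u_D\otimes v_D\in(V\otimes V)^{\otimes D},\qquad W(D)=\mathbb C[\operatorname{Sym}(D)]\,w_D.$$
Let $\mathcal S(D)$ be the support of $W(D)$. Then $\mathcal S(D)\subseteq K(\mu)$.

The *standard diagram* $D(\mu)$ has, for each part $a$ of $\mu$ counted with multiplicity, one cell at each of the $a$ positions of level $a$. It is a $\mu$-diagram. We write $\mathcal S(\mu)=\mathcal S(D(\mu))$.

**Lemma 1.** *Let $D_1$ be an $\alpha$-diagram and $D_2$ a $\beta$-diagram. Suppose that every part of $\alpha$ exceeds every part of $\beta$, and every level in $D_1$ exceeds every level in $D_2$. Then $D=D_1\sqcup D_2$ is an $(\alpha\cup\beta)$-diagram, and*
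$$\mathcal S(D)\supseteq\mathcal S(D_1)*\mathcal S(D_2).$$

*Proof.* Let $\alpha$ have $s$ parts, and call $e_a$ *high* if $a>s$. In every cell, project $V\otimes V$ onto the span of the $e_a\otimes e_b$ in which both letters or neither are high. This projection commutes with $\operatorname{Sym}(D)$.

Consider a surviving term of $w_D$, and let $C$ be its set of high cells. Row $i$ contains $\max(\alpha'_i+\beta'_i-s,0)=\beta'_i$ cells of $C$, and so does column $i$. Hence $C$ and $D_2$ have the same size and the same sum of levels. The hypothesis on levels forces $C=D_2$.

By Laplace expansion, the image of $w_D$ is therefore $\pm w_{D_1}\otimes w_{D_2}$, with the letters on $D_2$ shifted by $s$. Under $\operatorname{Sym}(D_1)\times\operatorname{Sym}(D_2)$ this generates $W(D_1)\boxtimes W(D_2)$. Translates of this space by different cosets have different sets of high cells, so their sum is direct. Thus $W(D)$ maps onto the induced module. ∎

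If $\lambda=(a^m)$ is a rectangle, the rows and columns of $D(\lambda)$ are the same sets of cells. So $u_D=\pm v_D$, the invariant pairing is nonzero on $w_D$, and $(am)\in\mathcal S(\lambda)$. For a general $\lambda$, with distinct parts $a_i$ of multiplicities $m_i$, Lemma 1 now gives
$$\mathcal S(\lambda)\supseteq[\gamma],\quad\text{where $\gamma$ has the parts }a_im_i.\tag{1}$$
In particular $\mathcal S(\lambda)$ always contains the one-row partition.

### Two-row diagrams

For an integer $B\ge3$ put
$$\beta(B)=\big(\lfloor B/2\rfloor+1,\ \lceil B/2\rceil-1\big).$$
Define a $\beta(B)$-diagram $P_B$ as follows.

* If $B=2a-1$, let $P_B=D((a,a-1))$.
* If $B=2a-2$, let $P_B$ be $P_{B-1}$ together with one cell at $(a,a)$.

In both cases the lowest level is the second part of $\beta(B)$. Call a partition $\tau$ *paired* if $\tau_1=\tau_2$ and $\tau_3=\tau_4$.

**Lemma 2.**

*(a) $\mathcal S(P_B)$ contains every partition of $B$ that has at most four rows and is not paired. For odd $B$, these are all the partitions of $B$ with at most four rows.*

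*(b) Every partition of $B+1$ with at most four rows contains a member of $\mathcal S(P_B)$.*

*Proof.* (a) Only the letters $e_1,e_2$ occur, so we may view $w=w_{P_B}$ as a multilinear form in $2\times2$ matrices $X_1,\dots,X_B$.

For $B=2a-1$, order the cells as $(a,1),(a-1,1),(a-1,2),\dots,(1,a)$. Consecutive cells share a column and a row alternately. The first cell is alone in its row and the last is alone in its column. Let $\eta=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and let $\bar X=-\eta X^{\mathsf T}\eta$ be the adjugate of $X$. Contracting indices along this path gives
$$w=\pm(X_1\bar X_2X_3\cdots X_B)_{11}\qquad(B\text{ odd}),$$
and consequently
$$w=\pm(X_1\bar X_2X_3\cdots X_{B-1})_{11}\,(X_B)_{11}\qquad(B\text{ even}).$$

Let $q_1=I$, $q_2=\operatorname{diag}(i,-i)$, $q_3=\eta$ and $q_4=q_2q_3$ be the quaternion units. Then $\bar q_aq_a=I$, and for $a\ne b$
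$$q_a\bar q_b=-q_b\bar q_a,\qquad \bar q_aq_b=-\bar q_bq_a.\tag{2}$$
Put $g=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, $g'=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $\phi(X)=(gXg')_{11}$. The values of $\phi$ on $q_1,\dots,q_4$ are $3,-i,-1,3i$. They are nonzero and their squares sum to zero. Since $g,g'\in\mathrm{SL}_2$, the substitution $X_j\mapsto gX_jg'$ replaces $(\cdot)_{11}$ by $\phi$ in both formulas for $w$. We make this substitution, which does not change the support.

Given $\tau$, divide $1,\dots,B$ into intervals whose lengths are the column heights of $\tau$. On each interval, of length $r$ say, insert $q_1\wedge\dots\wedge q_r$. The resulting tensor generates $S^\tau$, which is self-dual. So it suffices to show that $w$ does not vanish on this tensor.

Expand the wedges. By (2), the alternating product $X_1\bar X_2X_3\cdots$ of all $B$ factors, multiplied by the sign of the term, is the same element $Z\in\{\pm q_1,\dots,\pm q_4\}$ for every term. For odd $B$, the value of $w$ is thus a nonzero multiple of $\phi(Z)\ne0$.

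Let $B$ be even. As $\tau$ is not paired, it has a column of height $r\in\{1,3\}$. Put this column last. Using $\bar X_BX_B=I$, the value of $w$ is a nonzero multiple of
$$\sum_{a=1}^r\phi(Zq_a)\phi(q_a).$$
For $r=1$ this is nonzero. The same sum taken over all four $a$ vanishes: if $Z=\pm I$ it is $\pm\sum\phi(q_a)^2$, and otherwise its terms cancel in pairs because $Z^2=-I$. So for $r=3$ the sum equals $-\phi(Zq_4)\phi(q_4)\ne0$.

(b) For odd $B$, remove any corner. Let $B$ be even. If the partition has two corners, the two partitions obtained by removing one of them cannot both be paired. Otherwise it is a rectangle of odd size at least $5$. Removing its corner gives $(B)$, or $(x,x,x-1)$ with $x\ge3$, and neither is paired. ∎

**Proposition 3** ([O1, Theorem 3.1]). *$\mathcal S(\rho_k)$ contains every partition of $N_k$.*

*Proof.* We first treat $\nu\trianglelefteq\rho_k$. The diagram $D=D(\rho_k)$ is the Young diagram of $\rho_k$. The vectors $u=u_D$ and $v=v_D$ generate the same module $U\cong S^{\rho_k}$. They span its lines of row-alternating and column-alternating vectors respectively.

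Antisymmetrizing $u\otimes v$ over the row group gives $u\otimes\tilde v$, where $\tilde v$ is the row-symmetrization of $v$. Here $\tilde v\ne0$, since the Young symmetrizer acts nontrivially on $U$. An isomorphism $U\otimes\operatorname{sgn}\cong U$ takes $\tilde v$ to a nonzero multiple of $u$. So $W(D)\otimes\operatorname{sgn}$ contains a copy of the module generated by $u\otimes u$.

Apply $e_a\otimes e_b\mapsto e_{a+b-1}$ in each cell of $u\otimes u$. In a row with $r$ cells, the new indices sum to $r^2$. Their squares therefore sum to at least $r^3$, with equality only for the word $e_r^{\otimes r}$, whose coefficient is $\pm r!$. Project onto the words whose total sum of squares is $\sum_{r\le k}r^3$. This leaves a nonzero multiple of one word, which generates $M^{\rho_k}$. By (F1), $\mathcal S(\rho_k)$ contains every $\nu\trianglelefteq\rho_k$.

Now use induction, the cases $k\le1$ being clear. By Lemma 1, $\mathcal S(\rho_k)$ contains
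$$\{(k)\}*\mathcal S(\rho_{k-1})\quad\text{and}\quad\mathcal S(P_{2k-1})*\mathcal S(\rho_{k-2}).$$
By (F2) and Lemma 2, these cover every $\nu$ with $\nu_1\ge k$ or $\Sigma_4(\nu)\ge2k-1$. Any other $\nu$ has $\nu_1<k$ and $\Sigma_3(\nu)\le2k-2<\Sigma_2(\rho_k)$. It also has $\Sigma_j(\nu)\le j(k-1)/2\le\Sigma_j(\rho_k)$ for $4\le j\le k$. Hence $\nu\trianglelefteq\rho_k$. ∎

## 4. Proof of Theorem A

We construct $\mu\vdash n$, with distinct parts and not a staircase, such that
$$\nu\in K(\mu)\ \text{ or }\ \nu'\in K(\mu)\qquad\text{for every }\nu\vdash n.\tag{3}$$
Such a $\mu$ has $\mu_1>\mu'_1$, so $\chi^\mu|_{A_n}$ is irreducible. Every irreducible character of $A_n$ occurs in some $\chi^\nu|_{A_n}=\chi^{\nu'}|_{A_n}$. So (3) implies that $\chi^\mu|_{A_n}$ is universal.

We use one elementary estimate. If $\nu$ contains the cell $(p,p)$, then
$$|\nu|\le\Sigma_p(\nu)+\Sigma_p(\nu')-p^2+(\nu_p-p)(\nu'_p-p)\le\frac{\Sigma_p(\nu)\,\Sigma_p(\nu')}{p^2}.\tag{4}$$
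The second inequality uses $\nu_p\le\Sigma_p(\nu)/p$ and its conjugate. If $(p,p)\notin\nu$, every cell lies in the first $p$ rows or the first $p$ columns.

### The range $5\le n\le325$

Choose $k$ with $N_{k+2}<n\le N_{k+3}$, so that $0\le k\le22$. Put
$$B=n-N_k\in[2k+4,\,3k+6],\qquad \mu=\beta(B)\cup\rho_k.$$
The second part of $\beta(B)$ exceeds $k$. By Lemma 1 and Proposition 3,
$$K(\mu)\supseteq\mathcal S(P_B)*[1^{N_k}].$$
Hence, by (F2) and Lemma 2,
$$\nu\notin K(\mu)\ \Longrightarrow\ \Sigma_4(\nu)\le B,\text{ with equality only if $\nu$ is paired.}\tag{5}$$

If $k=0$, then $n\in\{5,6\}$. By (5), a partition outside $K(\mu)$ has at least five rows or is $(3,3)$ or $(2,2,1,1)$. None of these has its conjugate in the same list, so (3) holds.

Let $k\ge1$, and suppose that $\nu,\nu'\notin K(\mu)$. If $(4,4)\in\nu$, then (4) and (5) give $N_k\le B^2/16-B$. This is impossible. The right side is convex in $B$ and vanishes at $B=0$, and at $B=3k+6$ it equals
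$$N_k-\frac{60+20k-k^2}{16}<N_k.$$

So $(4,4)\notin\nu$. Let $c$ be the number of cells of $\nu$ in the upper left $4\times4$ square. Let $t$ be the number below row $4$, and $t'$ the number to the right of column $4$. Then $n=c+t+t'$, so
$$c+(t-N_k)+(t'-N_k)=B-N_k\le3k+6-N_k\le9.\tag{6}$$
The last inequality is an equality only for $k=2,3$.

By (5), $t,t'\ge N_k\ge1$. Thus $\nu_1,\nu'_1\ge5$ and $c\ge7$. If $\nu$ or $\nu'$ were paired, we would have $c\ge10$, contrary to (6). So $t,t'\ge N_k+1$, and equality holds throughout (6). This leaves two cases:

* $\mu=(7,5,2,1)=\rho_4+(3,2)$ and $\nu=(8,1^7)=(3,1^7)+(5)$;
* $\mu=(8,7,3,2,1)=\rho_5+(3,3)$ and $\nu=(11,1^{10})=(5,1^{10})+(6)$.

In both cases $\nu\in K(\mu)$ by Proposition 3 and (F4). This contradiction proves (3).

### The range $n\ge326$

Choose $k$ with $N_{k+4}<n\le N_{k+5}$, so that $k\ge21$. Then $B=n-N_k$ lies in $[4k+11,\,5k+15]$. Write $B=B_1+B_2$ with $B_2$ odd and $4\le B_1-B_2\le7$. Then $B_2\ge2k+3$. Put
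$$\mu=\beta(B_1)\cup\beta(B_2)\cup\rho_k.$$
The parts of $\mu$ strictly decrease in this order. Since $B_2$ is odd, $P_{B_2}$ is a standard diagram, and Lemma 1 applies twice:
$$K(\mu)\supseteq\big(\mathcal S(P_{B_1})*\{(1)\}\big)*\mathcal S(P_{B_2})*[1^{N_k-1}].$$

By Lemma 2, the first two factors contain all partitions with at most four rows of $B_1+1$ and of $B_2$ respectively. The partitions of $m$ with at most four rows are exactly those that dominate the division of $m$ into four nearly equal parts. By (F1), $K(\mu)\supseteq[\gamma]$, where $\gamma$ has eight parts at most $d=\lceil(B_1+1)/4\rceil$ and all other parts equal to $1$.

Every $\nu$ with $\Sigma_8(\nu)\ge8d$ dominates $\gamma$. Moreover
$$8d\le2B_1+8\le B+15\le5k+30.$$
If $\nu,\nu'\notin K(\mu)$, then $\Sigma_8(\nu)$ and $\Sigma_8(\nu')$ are at most $5k+29$. By (4) and the sentence after it,
$$n\le\max\big\{10k+58,\ (5k+29)^2/64\big\}.$$
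For $k\ge21$, both numbers are smaller than $(k+4)(k+5)/2<n$. This proves (3), and with it Theorem A. ∎

## 5. Tensor squares of general shapes

We first show that a block of many rows of similar length has a constituent with short rows.

**Lemma 4.** *Let $\alpha\vdash N$ have $s$ parts, and put $\Delta=\alpha_1-\alpha_s$. Then $\mathcal S(\alpha)$ contains a partition $\tau$ with at most $s^2$ rows and*
$$\tau_1\le N/s^2+s\sqrt{2(N+\Delta^2)}.$$

*Proof.* Let $u,v$ be the row and column tensors of $D(\alpha)$, normalized to length one, and let $w=u\otimes v$. As $w\in(\mathbb C^{s^2})^{\otimes N}$, every member of $\mathcal S(\alpha)$ has at most $s^2$ rows.

For distinct cells $x,y$ we have
$$\langle w,(xy)w\rangle=\langle u,(xy)u\rangle\,\langle v,(xy)v\rangle.$$
The first factor is $-1$ if $x$ and $y$ share a row. Suppose they lie in different rows, of sizes $r$ and $r'$. Then only words with equal letters at $x$ and $y$ contribute, and the factor is $1/\max(r,r')$. The second factor is computed in the same way from the columns.

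The product is always at most $1$. It is at most $1/s^2$ unless the two cells have the same position, or both lie in rows with fewer than $s$ cells, or both lie in such columns. There are at most $Ns+2(s\Delta)^2$ exceptional ordered pairs.

The element $\sum_{x\ne y}(xy)$, summed over ordered pairs, acts on $S^\tau$ as the scalar $\sum_i\tau_i^2-\sum_j(\tau'_j)^2$. The isotypic components of $w$ are orthogonal, so some $\tau\in\mathcal S(\alpha)$ satisfies
$$\sum_i\tau_i^2-\sum_j(\tau'_j)^2\le N^2/s^2+Ns+2s^2\Delta^2.$$
Since $\sum_j(\tau'_j)^2\le Ns^2$, we obtain
$$\sum_{i=1}^{s^2}\Big(\tau_i-\frac N{s^2}\Big)^2=\sum_i\tau_i^2-\frac{N^2}{s^2}\le2s^2(N+\Delta^2).\qquad∎$$

In the rest of this section and in §6, $n$ is large and
$$L=\lceil n^{1/1000}\rceil,\qquad H=\sqrt n\log n,\qquad b=\sqrt n/L^4,$$
$$h=\sqrt n/L^{15},\qquad Q=L^{10}\sqrt n,\qquad R=L^{16}n^{1/3}.$$
These parameters satisfy
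$$QR\le bh,\qquad 6bH\le n/L^2,\qquad Q/b\le h/4,\qquad h^2/(RH)\ge n^{1/10}.\tag{7}$$

Call a partition *tame* if:

* **(T1)** $am^3\le L^2\sqrt n$ for every part $a$, where $m$ is its multiplicity;
* **(T2)** consecutive distinct parts differ by at most $L^2n^{1/6}$;
* **(T3)** it has at least $L^7$ distinct parts.

Call $\alpha$ a *layer* if $|\alpha|\le Q$ and $\mathcal S(\alpha)$ contains a partition with at most $R$ rows and at most $b$ columns.

**Lemma 5.** *A tame partition $\lambda$ is a union of layers $\alpha^1,\dots,\alpha^r$ with $\mathcal S(\lambda)\supseteq\mathcal S(\alpha^1)*\dots*\mathcal S(\alpha^r)$.*

*Proof.* Divide the distinct parts into consecutive groups, each with between $L^7$ and $2L^7$ values. Keep all copies of a part together. Lemma 1 gives the inclusion.

By (T1), every part satisfies $am\le L^2\sqrt n$ and $m\le L^{2/3}n^{1/6}$. In the notation of Lemma 4, each group therefore has
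$$N\le Q,\qquad L^7\le s\le L^8n^{1/6},\qquad N/s^2\le\sqrt n/L^5.$$
By (T2), $\Delta^2\le4L^{18}n^{1/3}\le Q$. Lemma 4 gives $\tau$ with at most $R$ rows and
$$\tau_1\le\sqrt n/L^5+2L^{13}n^{5/12}\le b.\qquad∎$$

**Lemma 6.** *Let $\alpha^1,\dots,\alpha^r$ be layers. Let $\xi$ be a partition of $F+\sum|\alpha^i|$ whose first $\lfloor b\rfloor$ columns contain at most $F-QR$ cells. Then*
$$\xi\in\{\xi^0\}*\mathcal S(\alpha^1)*\dots*\mathcal S(\alpha^r)$$
*for some $\xi^0\subseteq\xi$ of size $F$.*

*Proof.* Suppose $r\ge1$. At least $QR$ cells of $\xi$ lie in rows longer than $b$. So either $\xi_1\ge Q$, or more than $R$ rows are longer than $b$. In both cases $\xi$ contains a member of $\mathcal S(\alpha^r)$, by (1) or by the definition of a layer.

Remove this member using (F2). The resulting subpartition of $\xi$ satisfies the hypothesis for $\alpha^1,\dots,\alpha^{r-1}$, and we finish by induction. ∎

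Call $\lambda$ *admissible* if it is tame, $n/L^2\le|\lambda|\le n$, and its parts not exceeding $\sqrt n/L^7$ have sum at least $2bh=2n/L^{19}$.

**Proposition 7.** *Let $\lambda$ be admissible, and let $\nu\vdash|\lambda|$ have at most $H$ rows. Let $M$ be the number of cells of $\nu$ in columns higher than $h$. If $M=0$ or $M\ge n/L^2$, then $\nu\in\mathcal S(\lambda)$.*

*Proof.* A part $a\le\sqrt n/L^7$ of $\lambda$ satisfies $am=(a^2\cdot am^3)^{1/3}\le b$. Take the smallest distinct parts of $\lambda$, with all their copies, until their sum $F$ first reaches $2bh$. Then $F\le3bh$. Call the resulting partition $\lambda^0$.

By (1), $\mathcal S(\lambda^0)\supseteq[\gamma]$ for some $\gamma$ with all parts at most $b$. Since $F/h\ge b$, every partition of $F$ with at most $h$ rows dominates $\gamma$, and so lies in $\mathcal S(\lambda^0)$.

The rest of $\lambda$ is tame, since each distinct part accounts for at most $L^2\sqrt n$ cells. Divide it into layers $\alpha^1,\dots,\alpha^r$ by Lemma 5. By Lemma 1,
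$$\mathcal S(\lambda)\supseteq\mathcal S(\lambda^0)*\mathcal S(\alpha^1)*\dots*\mathcal S(\alpha^r).$$
It suffices to find a set $I$ of indices and a partition $\xi$ with at most $h$ rows such that $\nu$ lies in the $*$-product of $\{\xi\}$ and the $\mathcal S(\alpha^i)$, $i\in I$. Indeed, $bh\le F-QR$ by (7). So Lemma 6 then applies to $\xi$ and the other layers, and its $\xi^0$ lies in $\mathcal S(\lambda^0)$.

If $M=0$, take $I=\varnothing$ and $\xi=\nu$. Otherwise let $1,\dots,J$ be the columns higher than $h$, and put
$$x_j=\nu'_j-h/2\quad(j\le J),\qquad E=\sum_{j\le J} x_j.$$
By (7), $J\ge M/H\ge6b$ and $E\ge M/2\ge bH$. Also $|\nu|-E\ge Jh/2\ge F$, so the layers have total size at least $E$. Choose $I$ with
$$E-Q\le\sum_{i\in I}|\alpha^i|\le E.$$
For $i\in I$, choose $\tau^i\in\mathcal S(\alpha^i)$ with at most $R$ rows and at most $b$ columns.

Divide a circle of length $E$ into half-open arcs of lengths $x_1,\dots,x_J$. Independently for each $i\in I$, attach the columns of $\tau^i$ to equally spaced points on the circle and rotate them uniformly at random. The spacing is at least $E/b\ge H$, so each arc receives at most one column of $\tau^i$.

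Let $Y_{ij}\in[0,R]$ be the height of the column of $\tau^i$ in arc $j$, or $0$ if there is none. Put $Y_j=\sum_{i\in I}Y_{ij}$. Since $\mathbb EY_{ij}=|\alpha^i|x_j/E$, we have
$$|\mathbb EY_j-x_j|\le Q/b\le h/4,\qquad\operatorname{Var}Y_j\le R\,\mathbb EY_j\le RH.$$
Bernstein's inequality gives
$$\mathbb P\big(|Y_j-\mathbb EY_j|>h/4\big)\le2\exp\big(-h^2/(64RH)\big).$$
By (7) and a union bound, some outcome has $0\le\nu'_j-Y_j\le h$ for all $j\le J$.

Let $\xi$ have the column heights $\nu'_j-Y_j$ for $j\le J$ and $\nu'_j$ for $j>J$. Repeated use of (F3) shows that $\xi$ and $I$ have the required property. ∎

## 6. Proof of Theorem C

We construct decompositions $\mu=\sigma\cup\pi$ and $\sigma'=\gamma\cup\kappa$. The partitions $\pi$ and $\kappa$ will be admissible, with sizes that can be adjusted exactly, and $\gamma$ will be almost a staircase. Put $t=\lceil\log^3n\rceil$.

Let $a_1<\dots<a_k$ be the distinct parts of $\mu$. Put $a_0=0$ and $g_i=a_i-a_{i-1}$. Note that $k\le\sqrt{2n}$. The gap $g_i$ is the multiplicity in $\mu'$ of the part $\mu'_{a_i}\ge k-i+1$. So (H) gives
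$$g_i\le L^{1/3}n^{1/6}\ \text{ for all }i,\qquad g_i\le(2L)^{1/3}\ \text{ for }i\le k/2.\tag{8}$$
If exactly $u$ gaps equal $1$, then $a_i\ge2i-u$, so $n\ge\sum a_i\ge k^2-uk$. Hence $u\ge\varepsilon\sqrt n$.

**Step 1: splitting off $\pi$.** Since $u\ge\varepsilon\sqrt n$, we can fix $L$ pairs $\{i-1,i\}\subseteq[1,k]$ with $g_i=1$, at distance at least $2$ from each other and from the multiples of $L$. Call an index $i\le k/2$ *free* if it lies in no pair and is not a multiple of $L$. There are $f\ge k/3$ free indices. Consecutive free indices differ by at most $3$, so the corresponding parts differ by at most $L$, by (8).

Let $O$ consist of the multiples of $L$ in $[1,k]$, one index from each pair, and any $t$ free indices. Let $\sigma$ have the parts $a_i$ with $i\notin O$, once each. Write $\mu=\sigma\cup\pi$.

Move the $t$ free indices from the lowest choice to the highest, one step at a time. There are $t(f-t)\ge2H$ steps, and each increases $|\pi|$ by an amount between $1$ and $L$. The choices within the pairs add any amount from $0$ to $L$. So $|\pi|$ takes every integer value in an interval of length at least $2H$.

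Every such $\pi$ is admissible. It inherits (T1) from $\mu$. It has the part $a_i\ge i$ whenever $L\mid i$. Together with (8), this gives (T2), (T3) and $|\pi|\ge n/(3L)$. For $i\le\sqrt n/L^8$, (8) gives $a_i\le\sqrt n/L^7$. So the parts of $\pi$ not exceeding $\sqrt n/L^7$ have sum at least $n/(3L^{17})$.

**Step 2: splitting off $\kappa$.** Fix any choice of $O$. The distinct parts of $\sigma'$ are $1,\dots,k_1$, where $k_1=k-|O|=k-o(\sqrt n)$ does not depend on the choice.

A run of consecutive indices in $O$ has length at most $2t+1$. So the multiplicity $m=\sigma_j-\sigma_{j+1}$ of $j$ in $\sigma'$ is a sum of at most $2t+2$ gaps $g_i$, each with $\mu'_{a_i}\ge j$. By (H),
$$jm^3\le(2t+2)^3L\sqrt n\le L^2\sqrt n.$$
Thus $\sigma'$ satisfies (T1).

Among any $L$ consecutive integers in $[1,k_1]$, at least one is a repeated part of $\sigma'$. Otherwise $\sigma$ would have $L$ consecutive integers as parts, and the index of one of them would be a multiple of $L$.

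Put $k_0=k_1-\lceil\sqrt n/\log n\rceil$. Let $O'$ be any $t$-element set of integers in $(k_0,k_1]$. Let $\gamma$ have the parts $\{1,\dots,k_1\}\setminus O'$, once each, and write $\sigma'=\gamma\cup\kappa$. As $O'$ varies, $|\kappa|$ takes every integer value in an interval of length $t(k_1-k_0-t)\ge2H$.

Every such $\kappa$ satisfies (T1) and has a part among any $L$ consecutive integers in $[1,k_1]$. So $\kappa$ is tame, $|\kappa|\ge n/(3L)$, and its parts not exceeding $\sqrt n/L^7$ have sum at least $n/(3L^{15})$. Hence $\kappa$ is admissible.

The parts of $\gamma$ exceeding $k_0$ form a tame partition. By Lemma 1, Proposition 3 and Lemma 5, there are layers $\alpha^i$ with
$$\mathcal S(\gamma)\supseteq[1^F]*\mathcal S(\alpha^1)*\dots*\mathcal S(\alpha^r),\qquad F=N_{k_0}=k^2/2-o(n).\tag{9}$$

**Step 3: distributing the columns of $\nu$.** Let $T(\nu)\le(k^2-\varepsilon n)/2$. Call a column of $\nu$ *medium* if its height lies in $(h,H]$. Reserve some columns as follows.

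* Reserve all columns higher than $H$ for $\gamma$.
* If the medium columns contain fewer than $3n/L^2$ cells, reserve them all for $\gamma$.
* Otherwise reserve disjoint sets of medium columns for $\pi$ and for $\kappa$, each containing between $n/L^2$ and $n/L^2+H$ cells.

At most $T(\nu)+3n/L^2<F$ cells are reserved. So the unreserved columns contain more than $n-F$ cells, and $n-F\ge|\pi|+|\kappa|$ for all choices of $O$ and $O'$.

The columns reserved for $\pi$ contain fewer than $n/(3L)$ cells, which is less than every possible $|\pi|$. Add unreserved columns to them one at a time. Each adds at most $H$ cells, so by Step 1 the total at some point equals $|\pi|$ for a choice of $O$. Fix this choice, and let $\nu^\pi$ consist of these columns.

In the same way, use Step 2 and the remaining unreserved columns to choose $O'$ and $\nu^\kappa\vdash|\kappa|$. All other columns form $\nu^\gamma\vdash|\gamma|$. Thus
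$$\nu=\nu^\gamma+\nu^\kappa+\nu^\pi.$$

Proposition 7 gives $\nu^\pi\in K(\pi)$ and $\nu^\kappa\in K(\kappa)$. The first $\lfloor b\rfloor$ columns of $\nu^\gamma$ contain at most $T(\nu)+bH\le F-QR$ cells. So $\nu^\gamma\in K(\gamma)$ by (9) and Lemma 6. Now (F4) gives $\nu^\gamma+\nu^\kappa\in K(\sigma')=K(\sigma)$, and then $\nu\in K(\mu)$.

Finally, any $\nu\vdash n$ has at most $n/H$ rows and at most $n/H$ columns longer than $H$. Hence
$$T(\nu)+T(\nu')\le n+n/\log^2n\le k^2-\varepsilon n.$$
So what we have proved applies to at least one of $\nu$ and $\nu'$. ∎

## 7. Proof of Theorem B

Write "whp" for "with probability tending to $1$", and put $z=2\sqrt n$. We use four known results on Plancherel-random $\mu\vdash n$.

* **(P1)** The number of distinct parts of $\mu$, divided by $\sqrt n$, tends in probability to $32/(3\pi^2)=1.0807\ldots$. This is the case of hook length $1$ in [Bu, Lemma 2.1].
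* **(P2)** The variables $n^{-1/6}(\mu_i-z)$, $i=1,2,\dots$, converge jointly in distribution to the Airy ensemble, whose points decrease to $-\infty$ [BOO, Theorem 4].
* **(P3)** If $|\mu|$ is instead Poisson with mean $n$, the *particles* $\mu_i-i$ form a determinantal process on $\mathbb Z$. Its kernel is $\mathsf J(x,y)=\sum_{s\ge1}J_{x+s}(z)J_{y+s}(z)$, where $J_x$ is the Bessel function [BOO, Theorem 2 and §2].
* **(P4)** The variable $n\chi^\mu((12))/\chi^\mu(1)$ has a nondegenerate Gaussian limit [K]. It vanishes when $\mu=\mu'$, so whp $\mu\ne\mu'$.

**Lemma 8.** *Condition (H) holds whp.*

*Proof.* The measure is invariant under conjugation, so it suffices to treat the parts of $\mu'$.

*A lower bound for the density.* The functions $\psi_s(x)=J_{x+s}(z)$, $s\in\mathbb Z$, form an orthonormal basis of $\ell^2(\mathbb Z)$. The Bessel recurrence says that $\mathcal L\psi_s=s\psi_s$, where
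$$(\mathcal Lf)(y)=\tfrac z2\big(f(y-1)+f(y+1)\big)-yf(y).$$
The kernel $\mathsf J$ is the orthogonal projection onto the span of the $\psi_s$ with $s\ge1$. The density $p(x)=\mathsf J(x,x)$ is nonincreasing in $x$.

We claim that there are absolute constants $c,C>0$ such that
$$p(x)\ge c\sqrt{d/z}\qquad\text{whenever }d=z-x\in[Cz^{1/3},\,3z].\tag{10}$$
Put $\ell=\lceil C_1\sqrt{z/d}\,\rceil$. Let $f$ be a unit vector supported in $(x,x+\ell)$, obtained by rescaling a fixed smooth bump function. Then
$$((\mathcal L-d)f)(y)=\tfrac z2\big(f(y-1)-2f(y)+f(y+1)\big)-(y-x)f(y).$$
This vector has norm at most $O(z/\ell^2)+\ell$. That is at most $d/2$ if first $C_1$ and then $C$ are chosen large.

Expanding $f$ in the basis $\psi_s$ now gives $\|f-\mathsf Jf\|^2\le1/4$. Bounding $\mathsf J$ on the support of $f$ by its trace there, we get
$$3/4\le\langle f,\mathsf Jf\rangle\le\ell\,p(x).$$
This proves (10).

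*Gaps and counts.* Let $\delta=\omega n^{1/6}$, where $\omega\le\log n$ tends to infinity sufficiently slowly. By (P2), whp no particle exceeds $z+\delta$, at most $\log n$ particles exceed $z-\delta$, and $\mu'_1\le3\sqrt n$.

Let $x\in[-3\sqrt n,\,z-\delta]$ be an integer, and put $d=z-x$. By (10), $dp(x)\ge1$. In the process (P3), Hadamard's inequality for $I-\mathsf J$ and for $\mathsf J$ gives
$$\mathbb P(\text{the $m$ sites ending at $x$ are empty})\le e^{-mp(x)},$$
$$\mathbb P\big(\text{at least $r$ particles lie in }(x,z+\delta]\big)\le(2dp(x))^r/r!.$$
Both bounds are at most $e^{-\log^2n}$ when $m\ge\log^2n/p(x)$ and $r\ge dp(x)\log^2n$. Conditioning on $|\mu|=n$ multiplies probabilities by at most $O(\sqrt n)$. So whp, for all these $x$ simultaneously:

* an empty run ending at $x$ has length at most $\log^2n/p(x)$;
* at most $dp(x)\log^2n$ particles lie to the right of $x$.

*Conclusion.* Let $a$ be a part of $\mu'$ with multiplicity $m$. The $m$ sites ending at $x=\mu_a-a-1\ge-3\sqrt n$ are empty, and exactly $a$ particles lie to the right of $x$. If $x\le z-\delta$, then (10) gives
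$$am^3\le d\,p(x)^{-2}\log^8n=O(\sqrt n\log^8n).$$
Otherwise $a\le\log n$ and
$$m\le2\delta+1+\frac{\log^2n}{p(\lfloor z-\delta\rfloor)}=O(n^{1/6}\log^2n).$$
In both cases $am^3\le n^{0.501}$ for large $n$. ∎

*Proof of Theorem B.* By (P1) and Lemma 8, whp $\mu$ satisfies (H) and has $k\ge1.08\sqrt n$ distinct parts. Apply Theorem C with $\varepsilon=0.005$. Since $(1.08^2-0.005)/2>0.58$, this gives statement 2. It also gives (3), which together with (P4) proves statement 1. By (P4), whp $(\chi^\mu)^2$ does not contain the sign character.

It remains to treat the cube. Write $d_\xi=\chi^\xi(1)$, and let $\mathbb P$ denote Plancherel measure. There are at most $e^{\pi\sqrt{2n/3}}$ partitions of $n$, so whp $\mathbb P(\{\mu\})\ge e^{-3\sqrt n}$. Fix a $\mu$ with this property that satisfies statement 2.

Let $\nu\vdash n$ be arbitrary, and let $\Xi$ be the support of $S^\mu\otimes S^\nu$. The multiplicity of $S^\xi$ in this module equals the multiplicity of $S^\mu$ in $S^\nu\otimes S^\xi$, so it is at most $d_\nu d_\xi/d_\mu$. Comparing dimensions gives $\sum_{\xi\in\Xi}d_\xi^2\ge d_\mu^2$. Hence $\mathbb P(\Xi)\ge e^{-3\sqrt n}$.

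Put $r=\lceil\sqrt n\log n\rceil$. By the Robinson–Schensted correspondence and a union bound over decreasing subsequences,
$$\mathbb P(\xi'_1\ge r)\le\binom nr\frac1{r!}\le\Big(\frac{e^2n}{r^2}\Big)^r<e^{-3\sqrt n}.$$
So some $\xi\in\Xi$ has $T(\xi)=0$, and this $\xi$ lies in $K(\mu)$ by statement 2. Therefore
$$\big\langle(\chi^\mu)^3,\chi^\nu\big\rangle=\big\langle(\chi^\mu)^2,\chi^\mu\chi^\nu\big\rangle>0.\qquad∎$$

## References

[BOO] A. Borodin, A. Okounkov and G. Olshanski, *Asymptotics of Plancherel measures for symmetric groups*, J. Amer. Math. Soc. 13 (2000), 481–515.

[Bu] A. I. Bufetov, *On the Vershik–Kerov conjecture concerning the Shannon–McMillan–Breiman theorem for the Plancherel family of measures on the space of Young diagrams*, Geom. Funct. Anal. 22 (2012); arXiv:1001.4275.

[CHM] M. Christandl, A. W. Harrow and G. Mitchison, *Nonzero Kronecker coefficients and what they tell us about spectra*, Comm. Math. Phys. 270 (2007), 575–585.

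[HSTZ] G. Heide, J. Saxl, P. H. Tiep and A. E. Zalesski, *Conjugacy action, induced representations and the Steinberg square for simple groups of Lie type*, Proc. Lond. Math. Soc. 106 (2013), 908–930.

[I] C. Ikenmeyer, *The Saxl conjecture and the dominance order*, Discrete Math. 338 (2015), 1970–1975.

[K] S. Kerov, *Gaussian limit for the Plancherel measure of the symmetric group*, C. R. Acad. Sci. Paris Sér. I 316 (1993), 303–308.

[LS] S. Luo and M. Sellke, *The Saxl conjecture for fourth powers via the semigroup property*, J. Algebraic Combin. 45 (2017), 33–80.

[MS] N. Monteiro and A. Stasinski, *A tensor square theorem for characters of $\mathrm{GL}_n(q)$*, arXiv:2609.17319.

[O1] OpenAI, *A cyclic polytabloid proof of Saxl's conjecture*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *Universal tensor squares for symmetric groups*, preprint, September 2026, github.com/openai/math.

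[Se] M. Sellke, *Covering $\mathrm{Irrep}(S_n)$ with tensor products and powers*, arXiv:2004.05283.

[Sl] Z. Slonim, *The Saxl conjecture*, arXiv:2612.02906.

[Z] A. Zelevinsky, *Littlewood–Richardson semigroups*, in New Perspectives in Algebraic Combinatorics, MSRI Publ. 38 (1999), 337–345.
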